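\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\SSS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[The singular set in optimal transport]{Rectifiability of the singular set in optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 49Q22}
\keywords{Optimal transport, Monge-Amp\`ere equation, singular set, rectifiability}

\begin{document}

\begin{abstract}
We consider quadratic optimal transport from a bounded open subset of $\R^n$ onto an arbitrary bounded domain with smooth boundary. For measurable densities bounded above and below, the singular set has $\sigma$-finite $(n-1)$-dimensional Hausdorff measure. For continuous densities, it is countably $(n-1)$-rectifiable, and almost all of its points are discontinuities of the optimal map. No convexity or finite type condition is imposed, and finitely many derivatives of the boundary suffice.
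\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega,\Omega^*\subset\R^n$, $n\ge2$, be bounded open sets carrying probability densities $f$ and $g$ with
\begin{equation}\label{densities}
0<\lambda\le f\le\Lambda\ \text{ in }\Omega\quad\text{and}\quad \lambda\le g\le\Lambda\ \text{ in }\Omega^*.
\end{equation}
Among the maps that send $f\,dx$ to $g\,dy$, the quadratic cost is minimized by the gradient of a convex function $u$, see \cite{B91}. We take $u$ finite on $\R^n$. Thus
\begin{equation}\label{transport}
(Du)_\#(f\,dx)=g\,dy.
\end{equation}

Caffarelli \cite{C92} proved that $Du$ is regular when $\Omega^*$ is convex, and that it may jump otherwise. For general targets, regularity outside a closed Lebesgue null set is due to Figalli \cite{F10} in the plane and to Figalli and Kim \cite{FK10} in all dimensions. De Philippis and Figalli treated general costs \cite{DPF15} and asked how large the singular set can be \cite{DPF14}. Recently Chen, Li, Li, Liu and Wu \cite{CLLLW} bounded its Hausdorff dimension by $n-1$ when the domains and densities are smooth. Their proof loses an arbitrarily small amount in the exponent, so it says nothing about $\HH^{n-1}$.

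More is known for special targets. Separated components are studied in \cite{KM19,CL22}, and \cite{CLLLW} lists results for polygons and polyhedra. McCann and Rakshit \cite{MR26} bound the length of the singular set for planar polygons. They also raise the question of the size of the set of points that are limits of discontinuities without being discontinuities. Rakshit and Sen \cite{RS26} realize arbitrary analytic graphs as planar singular sets.

As in \cite{CLLLW}, let
\[
A=\{x\in\Omega:u\text{ is not differentiable at }x\},\qquad E=\{x\in\Omega\setminus A:Du(x)\in\partial\Omega^*\}.
\]
The \emph{singular set} is $\Sigma=A\cup E$. By \cite{FK10}, it is relatively closed and $u$ is locally $C^{1,\alpha}$ on $\Omega\setminus\Sigma$. For smooth densities, $\Omega\setminus\Sigma$ is exactly the set where $u$ is locally smooth with $D^2u>0$ \cite[Lemma~2.1]{CLLLW}. Our main result describes $\Sigma$ at the critical exponent.

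\begin{theorem}\label{main}
There is an integer $m=m(n,\Lambda/\lambda)$ with the following property. Let $\Omega,\Omega^*$ be bounded open sets, with $\partial\Omega^*$ of class $C^m$, and let $f,g$ be measurable probability densities satisfying \eqref{densities}.
\begin{itemize}
\item[(i)] The set $\Sigma$ has $\sigma$-finite $\HH^{n-1}$-measure.
\item[(ii)] If $f\in C(\Omega)$ and $g\in C(\overline{\Omega^*})$, then $\Sigma$ is countably $(n-1)$-rectifiable and
\[
\HH^{n-1}(\Sigma\setminus A)=0.
\]
In this case $m$ can be chosen to depend only on $n$.
\end{itemize}
\end{theorem}

Here rectifiable means contained, up to an $\HH^{n-1}$-null set, in countably many Lipschitz graphs. Part (i) has weaker hypotheses and a stronger conclusion than \cite[Theorem~1.1]{CLLLW}. Its exponent is optimal, since $A$ can have positive $\HH^{n-1}$-measure. Part (ii) covers every $C^\infty$ target, including those with lines tangent to infinite order. We do not prove that $\HH^{n-1}(\Sigma)$ is locally finite. We also leave open whether (ii) holds for densities that are only bounded, and whether $\dim_{\mathrm H}E\le n-2$ for smooth data.

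The set $A$ is covered by countably many Lipschitz graphs \cite{Z79}. The theorem therefore reduces to the following statement.

\begin{proposition}\label{key}
Under the hypotheses of Theorem~\ref{main}, $E$ has $\sigma$-finite $\HH^{n-1}$-measure. Under those of part \textup{(ii)}, $\HH^{n-1}(E)=0$.
\end{proposition}

We sketch the argument. The target is locally invariant under upward translations, and a comparison argument turns this into a H\"older estimate for the inverse map near $Du(E)$. This replaces the exceptional sets of \cite{CLLLW}. Next consider a section of the dual potential of height $h$ and diameter $a_1$, centered at $Du(x)$. The corresponding source region can be covered at cost $h^{n/2-1}a_1$. If $\partial\Omega^*$ runs along the section, this cost is bounded by the Lebesgue measure of a tube in a tangential parametrization of the graph of $Du$. If it does so at no small scale, the rescaled defining function tends to $\pm Y_1^k$. Convexity leaves only the case $+Y_1^k$ with $k$ even, and such points lie on Lipschitz graphs. This gives (i).

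For continuous densities, a boundary that looks flat at one scale stays flat, which is impossible over $E$. If $\HH^{n-1}(E)>0$, a blow-up at a typical point therefore gives a ruled hypersurface on which the limit potential is everywhere degenerate. The gradient must then collapse curves in this hypersurface, and its image is too small.

The dual potential, the covering cost, the Taylor rescaling of the boundary and the use of Macbeath regions and of the coordinate $x+y$ come from \cite{CLLLW}. Centered sections and the tangential Pogorelov estimate are Caffarelli's tools \cite{C92b,C96}. The volume arguments follow Mooney \cite{Mo15}.

Section~\ref{prelim} collects facts on convex functions, and Section~\ref{local} localizes the problem. The covering estimates are in Section~\ref{measures}. Sections~\ref{bounded} and~\ref{continuous} treat bounded and continuous densities.

\section{Preliminaries}\label{prelim}

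Constants $c,C>0$ never depend on the height $h$, and $\approx$ means comparability with such constants. We refer to \cite{F17} for the Monge-Amp\`ere measure $\mu_w$, its weak continuity, the comparison principle and interior regularity.

Let $w$ be a finite convex function on $\R^n$ whose graph contains no line. A \emph{support} at $y$ is an affine function $\ell\le w$ with $\ell(y)=w(y)$, and $\{w=\ell\}$ is its \emph{contact set}. A nontrivial segment is \emph{flat} if $w$ is affine on it. A point is \emph{extreme} if it is not the midpoint of a flat segment. A function given only near an extreme point is first extended from a smaller ball as the supremum of its supports. Put
\[
M_h(y)=\{z:w(y+z)+w(y-z)-2w(y)\le h\}.
\]
This is a symmetric convex body, continuous in $(y,h)$, and $\tau M_h\subset M_{\tau h}\subset M_h$ for $0<\tau\le1$. It shrinks to $\{0\}$ as $h\to0$ exactly when $y$ is extreme. On $y+M_h(y)$ we have $0\le w-\ell\le h$ for every support $\ell$ at $y$. Macbeath's overlap property takes the form
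\begin{equation}\label{macbeath}
\tfrac14M_h(y)\subset M_h(\bar y)\subset2M_h(y)\qquad\text{if }\bar y\in y+\tfrac12M_h(y).
\end{equation}
To check it, subtract a support at $y$. For $z\in M_h(y)$ we have $w(\bar y\pm z/2)\le h$, which gives the first inclusion. For the second, note that $y\pm z/2$ is the midpoint of $\bar y\pm z$ and $2y-\bar y$. We also note that if $y=\sum\lambda_iy^i$ is a convex combination and $w$ is affine on the convex hull of the $y^i$, then
\begin{equation}\label{vertex}
w\text{ is affine on the segment with endpoints }y\pm\lambda_i(y^i-y),
\end{equation}
because both endpoints lie in that hull.

By \cite{C92b}, there is an affine function $\ell_h$ with $\ell_h(y)=w(y)+h$ such that $S_h(y)=\{w<\ell_h\}$ is bounded and has barycenter $y$. This is the \emph{centered section}. Since $-(S_h-y)\subset n(S_h-y)$, for every support $\ell$ at $y$,
\begin{equation}\label{centered}
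\tfrac1nM_h\subset S_h-y\subset2nM_h\quad\text{and}\quad 0\le w-\ell\le(n+1)h\ \text{ on }S_h.
\end{equation}
By John's theorem there is a linear map $T_h$ with $T_hB_1\subset M_h\subset\sqrt n\,T_hB_1$. We let it send the coordinate vectors to the semiaxes of the John ellipsoid. Their lengths $a_1\ge\dots\ge a_n$ are continuous in $h$, and $e_h$ is the direction of the first. \emph{Normalized coordinates} are given by $y+T_hY$. Alexandrov's estimate reads
\begin{equation}\label{alex}
(\ell_h-w)^n\le C\,\operatorname{dist}(\cdot,\partial S_h)\,|S_h|\,\mu_w(S_h)\quad\text{in }S_h,
\end{equation}
with the distance measured in normalized coordinates. In particular, extreme points belong to $\operatorname{spt}\mu_w$. Conversely, if $K$ is convex and centrally symmetric, $\frac12K$ is its concentric half, and $0\le w-\ell\le h$ on $K$, then the gradient bound on $\frac12K$ gives
\begin{equation}\label{volume}
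|K|\,\mu_w(\tfrac12K)\le Ch^n.
\end{equation}

We use two further standard facts. The points where the subdifferential of a finite convex function has dimension at least two form an $\HH^{n-1}$-null set \cite{Z79}. A Borel set of positive $\HH^{n-1}$-measure carries a \emph{Frostman measure}, that is, a finite measure $\mathfrak m\ne0$ with $\mathfrak m(B_s(x))\le s^{n-1}$ for all balls \cite[Chapter~8]{Ma95}.

Choose $B_R\supset\overline\Omega$ and define
\[
v(y)=\max_{x\in\overline{B_R}}\{x\cdot y-u(x)\},\qquad \Delta(x,y)=u(x)+v(y)-x\cdot y.
\]
For $x\in B_R$, the function $\Delta(x,\cdot)$ is nonnegative, convex and $2R$-Lipschitz. It vanishes at $y$ if and only if $y\in\partial u(x)$, or equivalently $x\in\partial v(y)$. Moreover,
\begin{equation}\label{cross}
\Delta(x_1,y_2)+\Delta(x_2,y_1)=\Delta(x_1,y_1)+\Delta(x_2,y_2)+(x_1-x_2)\cdot(y_1-y_2).
\end{equation}
By \eqref{transport}, $\mu_v\ge(\lambda/\Lambda)\one_{\Omega^*}$. Since $Du\in\Omega^*$ almost everywhere in $\Omega$,
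\begin{equation}\label{hull}
\partial u(x)=\operatorname{conv}\bigl(\partial u(x)\cap\overline{\Omega^*}\bigr)\qquad(x\in\Omega).
\end{equation}

\section{Localization and section estimates}\label{local}

Fix a point of $E$. After translations and a rotation, it is the origin, $Du(0)=0$, and in a ball $B_{r_0}$
\[
\Omega^*=\{F>0\},\qquad F(y)=y_n-\varrho(y'),\qquad |D\varrho|\le\tfrac14.
\]
It suffices to prove Proposition~\ref{key} for $E_0=E\cap B_r$, where $r>0$ will be decreased finitely many times.

\subsection{H\"older continuity of the inverse map}

The next lemma takes the place of a doubling property, which $\one_{\Omega^*}$ need not have.

\begin{lemma}\label{squeeze}
Let $D$ be a bounded convex open set, $U$ a Borel set, and $\Phi$ an invertible affine map with $\Phi(D\cap U)\subset U$. Let $\phi\in C(\overline D)$ be convex, with $\phi=0$ on $\partial D$, $\min\phi\le-h$ and $\mu_\phi\le\Lambda_0\one_U$. If $w\ge0$ is convex near $\Phi(\overline D)$ and $\mu_w\ge\lambda_0\one_U$ in $\Phi(D)$, then
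\[
\sup_{\Phi(D)}w\ge Nh,\qquad N=(\lambda_0/\Lambda_0)^{1/n}|\det\Phi|^{2/n}.
\]
\end{lemma}

\begin{proof}
In $D$ we have $\mu_{w\circ\Phi}\ge(\det\Phi)^2\lambda_0\one_U\ge\mu_{N\phi}$. The comparison principle gives $w\circ\Phi-\sup_{\Phi(D)}w\le N\phi$. Evaluate this at the minimum of $\phi$.
\end{proof}

\begin{proposition}\label{holder}
There is $\beta=\beta(n,\Lambda/\lambda)\in(0,\frac12]$ such that $v\in C^{1,\beta}$ near $0$, $Dv(0)=0$, and for $x,y$ near $0$,
\begin{equation}\label{equation}
\mu_v=\frac{g}{f\circ Dv}\,\one_{\Omega^*}\,dy\quad\text{and}\quad |x-Dv(y)|\le C\Delta(x,y)^\beta.
\end{equation}
For continuous densities, $\beta$ depends only on $n$.
\end{proposition}

\begin{proof}
\emph{Step 1. One-sided decay.} The sets $N_h(x)=\{\Delta(x,\cdot)\le h\}$ shrink to $\partial u(0)=\{0\}$ as $(x,h)\to(0,0)$. Choose $r,h_0$ so that $\overline{B_{2r}}\subset\Omega$ and $N_{h_0}(x)\subset B_{r_0}$ for $|x|\le r$. Fix $|x_0|\le r$ and put
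\[
w=\Delta(x_0,\cdot),\qquad \phi_0(y)=\max_{|x|\le2r}\{(x-x_0)\cdot y-u(x)+u(x_0)\}.
\]
Then $\mu_{\phi_0}\le(\Lambda/\lambda)\one_{\Omega^*}$ by \eqref{transport}. Convexity of $u$ gives $\eta w\le\phi_0\le w$ with $\eta=r/(2R)$. Let $\xi$ be a unit vector with $\xi_n\ge\frac12$, so that $F$ increases in direction $\xi$, and set
\[
\omega(h)=\max\{p\cdot\xi:p\in\partial w(y),\ w(y)\le h\}\ge0.
\]
We claim that for $J$ large and $K=8(J+1)/\eta$,
\begin{equation}\label{decay}
\omega(h)\le(1-1/J)\,\omega(Kh)\qquad(Kh\le h_0).
\end{equation}
Suppose not, and let $M=\omega(Kh)>0$. Then $w$ has a support $\ell$ at a point of $\{w\le h\}$ whose slope $p$ satisfies $p\cdot\xi>(1-1/J)M$. Let $\phi=\phi_0-\frac\eta2\ell-2h$ and $D=\{\phi<0\}$, so that $\min\phi\le-h$. Since $w\ge\max(0,\ell)$, both $w$ and $|\ell|$ are at most $H=4h/\eta$ on $D$. Define
\[
\Phi(y)=y+s(y)\xi,\qquad s(y)=J(\ell(y)+H)/M.
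\]
Then $\det\Phi\ge J$, and $0\le s\le2JH/M$ on $D$. As long as $w\le Kh$, its slope in direction $\xi$ is at most $M$. Hence $w\le(2J+1)H<Kh$ on the segment from $y\in D$ to $\Phi(y)$. This segment thus stays in $B_{r_0}$, so $\Phi(D\cap\Omega^*)\subset\Omega^*$. Also
\[
0\le(w-\ell)(\Phi(y))\le(w-\ell)(y)+(M-p\cdot\xi)s(y)\le4H.
\]
Lemma~\ref{squeeze} gives $4H\ge cJ^{2/n}h$, which is false for large $J$. Iterating \eqref{decay}, we find $\beta>0$ such that
\begin{equation}\label{oneside}
(x-x_0)\cdot\xi\le C\Delta(x_0,y)^\beta\qquad(|x_0|\le r,\ x\in\partial v(y),\ \xi_n\ge\tfrac12).
\end{equation}

\step{Step 2. Localization.} If $x\in\partial v(0)\cap B_r$, apply \eqref{oneside} with $y=0$ to the pairs $(0,x)$ and $(x,0)$. Then $x\cdot\xi=0$ for an open set of directions, so $\partial v(0)=\{0\}$. Therefore $\partial v(\mathcal A)\subset\Omega$ for Borel sets $\mathcal A$ near $0$, and $\int_{\partial v(\mathcal A)}f=\int_{\mathcal A\cap\Omega^*}g$. After decreasing $r$ and $h_0$, we repeat Step 1 with $\phi_0=w$ and $\eta=1$. Now $\beta$ depends only on $n$ and on the ratio of the local bounds for $\mu_v$ in $\Omega^*$. For continuous densities this ratio may be assumed to be at most $2$.

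\step{Step 3. Conclusion.} For $x_i\in\partial v(y_i)$ near $0$, \eqref{oneside} and \eqref{cross} give
\[
|x_1-x_2|\le C\bigl((x_1-x_2)\cdot(y_1-y_2)\bigr)^\beta.
\]
Thus $v\in C^{1,\beta}$ and the equation follows. Given $x,y$, let $\bar x$ be the midpoint of $x$ and $Dv(y)$, and let $\bar y\in\partial u(\bar x)$. Then $(\bar x-Dv(y))\cdot(\bar y-y)=(x-\bar x)\cdot(\bar y-y)\le\Delta(x,y)$, which proves the last estimate.
\end{proof}

From now on, sections are those of $v$ unless stated otherwise. For $x\in E_0$ we write $y=Du(x)$ and take $M_h,S_h,T_h,a_i,e_h$ at $y$. Since $y+M_h\subset N_h(x)$, we have $a_1\to0$ as $h\to0$. Proposition~\ref{holder} and \eqref{alex} give
\begin{equation}\label{axes}
a_n/h\to\infty,\qquad a_1\cdots a_n\ge ch^{n/2},\qquad a_1\ge c\sqrt h.
\end{equation}
The rescaled boundary is described by
\[
\gamma=\max_{|Y|\le1}|F(y+T_hY)|\ge ca_n,\qquad P_h(Y)=F(y+T_hY)/\gamma.
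\]
By \eqref{hull} and the continuity of $Dv$, any $\bar y$ near $y$ is a convex combination
\begin{equation}\label{simplex}
\bar y=\sum_{i=0}^n\lambda_iy^i,\qquad y^i\in\overline{\Omega^*}\cap\partial u(Dv(\bar y)).
\end{equation}
The function $v$ is affine on the hull of the $y^i$. Since $u$ is differentiable at $x$, we have $y^i\to y$ as $\bar y\to y$.

\subsection{Half-space limits}

Let $\KK$ be the following class of convex functions $w\in C(\overline S)$. The domain $S$ is convex with barycenter $0$ and $B_{1/n}\subset S\subset B_{2n^2}$. We require $w=0$ on $\partial S$, $w(0)=-1$, and
\[
\kappa\one_H\le\mu_w\le(\Lambda/\lambda)^2\kappa\one_H,
\]
where $\kappa>0$ and $H$ is $\R^n$ or an open half-space with $0\in\partial H$. By \eqref{alex} and \eqref{volume}, $\kappa\approx1$ and $\KK$ is compact. The same estimates show the following. If along a sequence of sections $\Omega^*\cap S_h$ differs from $H\cap S_h$ by $o(|S_h|)$ in measure, with $H$ of this kind in normalized coordinates, then $(v-\ell_h)/h$ converges along a subsequence to an element of $\KK$.

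\begin{lemma}\label{strict}
A function $w\in\KK$ has no flat segment in $S\cap\overline H$.
\end{lemma}

\begin{proof}
We follow Caffarelli \cite{C92b}. Let $Z=\{w=\ell\}$ be a contact set containing such a segment. Since $w=0$ on $\partial S$ and $w<0$ in $S$, the set $Z$ has an extreme point $z_0\in S$. Then $z_0\in\operatorname{spt}\mu_w\subset\overline H$, so $Z$ contains a flat segment $[z_0,z_1]\subset S\cap\overline H$. Fix $z\in(z_0,z_1)$ so close to $z_0$ that, for small $h$, the section $S_h(z)$ of $w$ lies in a small ball around $z_0$ that misses $z_1$. The function $\ell_h-w$ is affine on $[z_0,z_1]$, equals $h$ at $z$, and is nonpositive at $z_1$. So it is at least $h$ at $z_0$. As $z\in\overline H$, \eqref{volume} gives $|S_h(z)|\le Ch^{n/2}$. By \eqref{alex}, $z_0+c(z_0-z)\in S_h(z)$ with $c$ independent of $h$. By \eqref{centered} this point belongs to $Z$, contradicting the choice of $z_0$.
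\end{proof}

\begin{lemma}\label{nohalf}
Let $x\in E_0$ and let $k$ be odd. It is impossible that every sequence $h\to0$ has a subsequence along which $P_h\to(\nu\cdot Y)^k$ locally uniformly, for some unit vector $\nu$.
\end{lemma}

\begin{proof}
Suppose it does. Along such a subsequence, apply \eqref{simplex} to $\bar y=y-\frac12T_h\nu$. The normalized vertices cannot all stay bounded, since $-\nu/2$ would then be a convex combination of points of $\{\nu\cdot Y\ge0\}$. So we may assume $|T_h^{-1}(y^0-y)|\to\infty$. Choose $h'$ with $y^0-y\in\partial(\frac1{2n}M_{h'})$. Then $h'\to0$ and $h'/h\to\infty$.

Normalizing at height $h'$ gives a limit $w\in\KK$. The point $y^0$ converges to some $Y^0\in S\cap\overline H$ with $Y^0\ne0$. Since $\bar y-y\in M_h$, a nonzero limit of $\bar y$ would give a flat segment centered at $0$. Half of it would lie in $\overline H$, so Lemma~\ref{strict} forces this limit to be $0$. But $v$ is affine on $[\bar y,y^0]$. Hence $[0,Y^0]$ is flat, which contradicts Lemma~\ref{strict}.
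\end{proof}

\section{Finite measures and coverings}\label{measures}

\subsection{Selection}

Below, $\HH^{n-1}_\eta$ is the Hausdorff premeasure with covers of diameter at most $\eta$. Measures of arbitrary sets are outer measures.

\begin{lemma}\label{selection}
Let $G\subset\R^n$ and let $\sigma$ be a finite Borel measure on $\R^N$. For $x\in G$ and small $h$, let $c_h(x)>0$, and let $Z_h(x)\subset\R^N$ be nonempty open sets that shrink to a point $z(x)$ as $h\to0$. Assume that
\[
\HH^{n-1}_{C\sqrt h}\bigl\{\bar x\in G:Z_{\bar h}(\bar x)\cap Z_h(x)\ne\varnothing\text{ for some }\bar h\le2h\bigr\}\le Cc_h(x).
\]
Then, for every $\delta>0$,
\[
\HH^{n-1}\Bigl\{x\in G:\limsup_{h\to0}\frac{\sigma(Z_h(x))}{c_h(x)}>\delta\Bigr\}\le\frac C\delta\,\sigma(z(G)).
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$ and an open set $O\supset z(G)$. For each $x$ in question choose $h(x)<\eta$ with $Z_{h(x)}(x)\subset O$ and $\sigma(Z_{h(x)}(x))>\delta c_{h(x)}(x)$. Go through the dyadic ranges of $h(x)$ in decreasing order. In each, select a maximal family of these sets that are disjoint from one another and from those already selected. Every $Z_{h(\bar x)}(\bar x)$ meets a selected $Z_{h(x)}(x)$ with $h(\bar x)\le2h(x)$. So the $\HH^{n-1}_{C\sqrt\eta}$-measure of the set is at most $C\sigma(O)/\delta$. Let $\eta\to0$ and minimize over $O$.
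\end{proof}

The hypothesis will be checked as follows. Let $x\in E_0$, $y_1\in y+\frac12M_h$ and $\Delta(\bar x,y_1)\le Ch$. The affine function $\Delta(\bar x,\cdot)-\Delta(x,\cdot)$ is at least $-h$ on $y_1+\frac12M_h$ and at most $Ch$ at $y_1$. Hence
\begin{equation}\label{box}
|T_h^{\mathsf T}(\bar x-x)|\le Ch.
\end{equation}
Such points $\bar x$ lie in a box with sides $Ch/a_i$. Covering it by balls of radius $h/a_1$ costs at most $Ch^{n-1}/(a_2\cdots a_n)$. By \eqref{axes}, this is at most a constant times
\[
\mathsf c_h=h^{n/2-1}a_1.
\]

\subsection{Tangential coordinates}

Let $Q$ be a positive definite symmetric $(n-1)\times(n-1)$ matrix with least eigenvalue $\lambda_Q$, and let $\zeta\in\R$. For $y\in\partial\Omega^*$ put
\[
z_{Q,\zeta}(x,y)=x'+(x_n-\zeta)D\varrho(y')+Qy'.
\]
Call $x$ \emph{compatible} with $(Q,\zeta)$ if $2|x_n-\zeta|\,\|D^2\varrho\|_\infty<\lambda_Q$. For compatible $x_i$, boundary points $y_i$, $z_i=z_{Q,\zeta}(x_i,y_i)$ and $d=y_1'-y_2'$, Taylor's formula for $\varrho$ gives
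\begin{equation}\label{tangential}
(x_1-x_2)\cdot(y_1-y_2)\le(z_1-z_2)\cdot d-\tfrac12Qd\cdot d.
\end{equation}
Combining this with \eqref{cross}, if $\Delta(x_i,y_i)\le2h$ and $|Q^{-1/2}(z_1-z_2)|\le3\sqrt h$, then
\begin{equation}\label{overlap}
Qd\cdot d\le Ch\quad\text{and}\quad\Delta(x_2,y_1)\le Ch,
\end{equation}
with $C$ independent of $Q,\zeta$. We write $z=z_{I,0}$ and work so near the origin that all source points are compatible with $(I,0)$. By \eqref{tangential}, $y'\mapsto z(Dv(y),y)$ is a homeomorphism onto an open set, and its inverse $y'(z)$ is $2$-Lipschitz. For $x\in E_0$ we abbreviate $z_{Q,\zeta}(x,Du(x))$ to $z_{Q,\zeta}(x)$.

For $x\in E_0$ define
\[
\Gamma_h=\partial\Omega^*\cap(y+\tfrac12M_h),\qquad Z_h^{Q,\zeta}(x)=z_{Q,\zeta}(x,\Gamma_h)+Q^{1/2}B_{\sqrt h},\qquad Z_h=Z_h^{I,0}.
\]
By \eqref{overlap} and \eqref{box}, Lemma~\ref{selection} applies to these sets, with $c_h=\mathsf c_h$, on any set of compatible points. Let $E_\delta$ be the set of $x\in E_0$ for which $\Gamma_h$ contains a connected set of diameter at least $\delta a_1$, for arbitrarily small $h$. By \eqref{tangential} with $x_1=x_2$, the map $Q^{-1/2}z_{Q,\zeta}(x,\cdot)$ expands distances by at least $c\sqrt{\lambda_Q}$. At such heights, therefore, $|Z_h^{Q,\zeta}(x)|\ge c\delta\,\mathsf c_h\sqrt{\lambda_Q\det Q}$. We conclude that
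\begin{equation}\label{tube}
\HH^{n-1}(G)\le\frac{C\,|z_{Q,\zeta}(G)|}{\delta\sqrt{\lambda_Q\det Q}}\qquad\text{for every set $G\subset E_\delta$ of compatible points.}
\end{equation}
In particular, $\HH^{n-1}(E_\delta)<\infty$.

\subsection{Estimates at almost every point}

Let $L_h$ be $\sqrt h$ times the least number of balls of radius $\sqrt h$ that cover $\Gamma_h$. Thus $|Z_h(x)|\approx h^{n/2-1}L_h$. Also put
\[
b_h=a_1\prod_{i\ge2}\max(1,a_i^2/h).
\]

\begin{lemma}\label{ae}
For $\HH^{n-1}$-almost every $x\in E_0$ there is $C$ such that, for all small $h$,
\begin{equation}\label{three}
L_h\le Ca_1,\qquad b_h\le Ca_1^{\beta/2},\qquad L_h\le h^{\beta/3}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{selection} for $Z_h$ and Lebesgue measure on a large ball, with $\delta\to\infty$.

For the second, let $\mathcal G=\{Dv(y)+y\}$, where $y$ runs over a compact neighborhood of $0$ in $\partial\Omega^*$. The function $z\mapsto x_n=\partial_nv(y(z))$ is $\beta$-H\"older, and $\mathcal G$ is a Lipschitz image of its graph. Hence $\mathcal G$ is covered by $Cs^{\beta-n}$ balls of radius $s$, and $\sigma=\operatorname{dist}(\cdot,\mathcal G)^{-\beta/2}\,d\mathcal L^n$ is finite on bounded sets. The sets
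\[
\widehat Z_h(x)=x+y+\tfrac12M_h+B_{\sqrt h}\subset\R^n
\]
lie within distance $Ca_1$ of $\mathcal G$, so $\sigma(\widehat Z_h(x))\ge ca_1^{-\beta/2}\prod_i\max(a_i,\sqrt h)$. Suppose $\widehat Z_{\bar h}(\bar x)$ meets $\widehat Z_h(x)$, with $\bar h\le2h$. Then $|x+y_1-\bar x-\bar y_1|\le3\sqrt h$ for some $y_1\in y+\frac12M_h$ and some $\bar y_1$ with $\Delta(\bar x,\bar y_1)\le2h$. By \eqref{cross}, $|x-\bar x|\le C\sqrt h$ and $\Delta(\bar x,y_1)\le Ch$. By \eqref{box}, Lemma~\ref{selection} applies with $c_h=\prod_{i\ge2}\min(h/a_i,\sqrt h)$. Since $\sigma(\widehat Z_h)/c_h\ge ca_1^{-\beta/2}b_h$, the second bound follows.

For the third, let $\mathfrak m$ be a Frostman measure on $E_0$ and fix $z\in\R^{n-1}$. Suppose $z\in Z_h(x_1)\cap Z_h(x_2)$, with associated boundary points $y_1,y_2$. Then \eqref{overlap} and \eqref{equation} give $|x_2-Dv(y_1)|\le Ch^\beta$ and $|z(x_2,y_1)-z|\le C\sqrt h$. So $\{x:z\in Z_h(x)\}$ lies in a cylinder of radius $C\sqrt h$ and length $Ch^\beta$. By Fubini's theorem,
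\[
\int|Z_h(x)|\,d\mathfrak m(x)\le Ch^{n/2-1+\beta}.
\]
Thus the sum of $h^{1-n/2-\beta/2}|Z_h(x)|$ over small dyadic $h$ is finite $\mathfrak m$-almost everywhere. The set where it diverges is Borel and carries no Frostman measure, so it is $\HH^{n-1}$-null. Finally, $L_h\le CL_{h'}$ for $h\le h'\le2h$.
\end{proof}

\section{Bounded densities}\label{bounded}

\subsection{Limits of normalized sections}

Set $\alpha=\beta/20$, $d=\lceil1/\alpha\rceil$ and $m=d+1$. A sequence $h\to0$ is \emph{admissible} for $x$ if $a_1^{d+1}=o(\gamma)$ along it. By Taylor's formula, a subsequence of $P_h$ then converges in $C^2_{\rm loc}$ to a polynomial $P$ of degree at most $d$, with $P(0)=0$ and $\max_{\overline{B_1}}|P|=1$. We call $P$ a \emph{limit polynomial}, and write $Y=(Y_1,Y'')$.

\begin{proposition}\label{classification}
Let $x\in E_0$ satisfy \eqref{three}. Along admissible sequences,
\begin{equation}\label{second}
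a_2^2\le Ca_1^{\beta/2}\gamma,
\end{equation}
so every limit polynomial has the form $P=p(Y_1)+\mathbf p(Y_1)\cdot Y''$. Moreover, one of the following holds.
\begin{enumerate}
\item Some limit polynomial has a zero $Y\in B_{1/4}$ with $\mathbf p(Y_1)\ne0$.
\item Along some admissible sequence, $a_2\approx a_1$. The corresponding limit polynomials are linear.
\item As $h\to0$, we have $a_2/a_1\to0$, the direction $e_h$ converges up to sign, and $P_h\to Y_1^k$ locally uniformly for some even $k\le d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Translate so that $y=0$. We choose the signs of $e_h$ consistently. If $h'\le h$, then $a_1(h')e_{h'}\in M_h$, and hence
\begin{equation}\label{turn}
|e_{h'}-e_h|\le Ca_2(h)/a_1(h').
\end{equation}

\step{Step 1. Admissible sequences exist.} Since $\gamma\ge ch$, a sequence with $a_1\le h^\alpha$ is admissible. So assume $a_1>h^\alpha$ for all small $h$. By \eqref{three}, $a_2^2\le Ch/a_1$, and thus $a_2/a_1\le h^{1/3}$. Summing \eqref{turn} over dyadic heights gives a unit vector $e$ with $|e_h-e|\le Ch^{1/3}$. Now $h^{4\alpha}e_{h^4}\in M_h$ and $B_h\subset M_h$, so $h^{4\alpha}e\in2M_h$.

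If $\partial_e^jF(0)=0$ for all $j\le d$, then each $te$ with $|t|\le h^{5\alpha}$ is within $o(h)$ of $\partial\Omega^*$. This gives $L_h\ge ch^{\beta/4}$, contrary to \eqref{three}. Hence $\partial_e^jF(0)\ne0$ for some $j\le d$. Then $\gamma\ge ca_1^j$, and every sequence is admissible.

\step{Step 2. The second axis.} If $\gamma\ge a_2^{3/2}$, then \eqref{second} is clear. Otherwise $n\ge3$, because $\gamma\ge ca_n$. Also the plane spanned by the first two axes is almost tangent to $\partial\Omega^*$, since the derivatives of $F$ along these axes at $0$ are at most $C\gamma/a_2\to0$.

Let $\phi$ be a function of two variables, bounded in $C^2(B_1)$, with $\phi(0)=0$. We claim that $|\{|\phi|\le\epsilon\}\cap B_{1/8}|\ge c\epsilon$ for $\epsilon\le1$. If $s=|D\phi(0)|\le\sqrt\epsilon$, use a disk of radius $c\sqrt\epsilon$. Otherwise use a strip of width $c\epsilon/s$ around a zero curve of length $cs$.

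Apply this to $P_h(Y_1,Y_2,0)$ with $\epsilon=ca_n/\gamma$. We obtain a subset of the plane, of area at least $ca_1a_2a_n/\gamma$, on which $|F|\le ca_n$. Projection in the $y_n$-direction maps it into $\Gamma_h$ and is bi-Lipschitz on it. With \eqref{axes}, this gives
\[
\frac{L_h}{a_1}\ge\frac{c\,a_2a_n}{\gamma\sqrt h}\ge\frac{c\,a_2^2}{\gamma}\Bigl(a_1\frac{a_2^2}h\prod_{i=3}^{n-1}\frac{a_i}{\sqrt h}\Bigr)^{-1}\ge\frac{c\,a_2^2}{\gamma\,b_h}.
\]
Now \eqref{three} yields \eqref{second}. The second derivatives of $P_h$ in $Y''$ are $O(a_2^2/\gamma)$, so $P$ is affine in $Y''$. If $a_2\approx a_1$, all second derivatives tend to zero.

\step{Step 3. Monomial limits.} Suppose (1) and (2) fail. Then $a_2/a_1\to0$ along admissible sequences. Every limit polynomial satisfies $|\mathbf p(t)|\le8|p(t)|$ for $|t|\le\frac18$. Therefore, for some $j\ge1$ and some polynomial $R$,
\begin{equation}\label{factor}
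P=Y_1^jR(Y),\qquad R(0)\ne0,\qquad |R(0,Y'')|\le(1+8|Y''|)\,|R(0)|.
\end{equation}
Let $k\le d$ be the least $j$ that occurs, and put
\[
\theta(h)=\partial_{e_h}^kF(0)/k!,\qquad \omega(h)=h+a_1^{d+1-k}/|\theta(h)|.
\]
If $\omega\to0$ along a sequence, then $\gamma\ge c|\theta|a_1^k$ and the sequence is admissible. Call $h$ \emph{good} if $|\theta(h)|a_1^k\ge c_1\gamma$. We fix $c_1<(4+8\sqrt n)^{-1}$ so small that there are good heights with $\omega\to0$. For a small $\delta>0$, let $h^+<h$ be the largest height with $a_1(h^+)=\delta a_1(h)$.

Consider good heights with $\omega(h)\to0$. Any limit polynomial satisfies \eqref{factor} with $j=k$ and $|R(0)|\ge c_1$. Its homogeneous part of degree $k$ is $R(0)Y_1^k$. For $h^+\le h'\le h$, the vector $V=T_h^{-1}(a_1(h')e_{h'})$ is bounded, and $|V_1|=(1+o(1))a_1(h')/a_1(h)$ by \eqref{turn}. Evaluating the Taylor term of degree $k$ at $V$ gives
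\begin{equation}\label{stable}
|\theta(h')|=(1+o(1))|\theta(h)|\qquad(h^+\le h'\le h).
\end{equation}
Next, $T_h^{-1}T_{h^+}B_1\subset B_{\sqrt n}\cap\{|Y_1|\le\delta\}$, so \eqref{factor} gives
\[
\gamma(h^+)\le\gamma(h)\,\delta^k\bigl((1+8\sqrt n)|R(0)|+C\delta+o(1)\bigr).
\]
Fix $\delta<\frac14$ with $C\delta\le c_1$. By \eqref{stable}, if $h$ is good and $\omega(h)$ is small enough, then $h^+$ is good and the second term of $\omega$ is at least halved.

Iterating gives a chain $h>h^+>h^{++}>\cdots$ of good heights with $\omega\to0$. By \eqref{stable},
\begin{equation}\label{slow}
|\theta(h)|=a_1^{o(1)}\qquad\text{as }h\to0.
\end{equation}
So every sequence is admissible and $a_1^{k+1}=o(\gamma)$. All limit polynomials have degree at most $k$, and by \eqref{factor} they equal $\pm Y_1^k$.

\step{Step 4. The sign.} By Lemma~\ref{nohalf}, $k$ is even. Then $\gamma\le Ca_1^2$, and \eqref{second} gives $a_2/a_1\le Ca_1^{\beta/4}$. Summing \eqref{turn} along the chain yields $|e_h-e|\le Ca_1^{\beta/4}$ for some $e$. Hence $\theta(h)$ converges at this rate, and its limit $\theta_0$ is nonzero by \eqref{slow}. If $\theta_0>0$, we have (3).

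Suppose $\theta_0<0$, and apply \eqref{simplex} to $\bar y=\frac12a_1e_h$. By \eqref{vertex} and \eqref{macbeath}, $\lambda_iy^i\in3M_h$ for all $i$. For some $i$, the vector $V=\lambda_iy^i$ satisfies $V\cdot e_h\ge a_1/(2n+2)$. Since $P_h\to-Y_1^k$, the Taylor terms of $F$ of degree less than $k$ are $o(a_1^k)$ at $V$, while the term of degree $k$ is at most $-ca_1^k$. As $y^i=V/\lambda_i$ with $\lambda_i\le1$, it follows that
\[
0\le F(y^i)\le-c|y^i|^k+C|y^i|^{k+1}.
\]
This is impossible, because $0\ne y^i\to0$.
\end{proof}

\subsection{The covering argument}

\begin{proposition}\label{sigmafinite}
The set $E_0$ has $\sigma$-finite $\HH^{n-1}$-measure.
\end{proposition}

\begin{proof}
By Lemma~\ref{ae}, Proposition~\ref{classification} applies almost everywhere. In cases (1) and (2), the implicit function theorem gives an arc in $\Gamma_h$ of diameter comparable to $a_1$. These points lie in $\bigcup_jE_{1/j}$, and each $E_{1/j}$ has finite measure by \eqref{tube}.

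Fix a small $\eta>0$. The points of type (3) split into countably many sets $G$, each with its own $k$, $e$ and $h_0$, such that for $x\in G$ and $h\le h_0$,
\[
|e_h-e|\le\eta,\qquad a_2\le\eta a_1,\qquad |P_h-Y_1^k|\le\eta\ \text{ in }B_{2n^2}.
\]
We may also assume that $Du(G)$ has diameter much less than $h_0$. Let $x,\bar x\in G$ be distinct, with images $y\ne\bar y$. Choose $h\le h_0$ with $\bar y-y\in\partial(\frac1{2n}M_h)$, and put
\[
Y=T_h^{-1}(\bar y-y),\qquad X=T_h^{\mathsf T}(\bar x-x)/h.
\]
Then $|X|\le C$ by \eqref{box}, and $|Y_1|\le\eta^{1/k}$ since $F(\bar y)=0$. Lemma~\ref{strict} with $H=\R^n$ and compactness give $X\cdot Y\ge c$, with $c$ independent of small $\eta$. Hence $|X''|\ge c$ and $|\bar x-x|\ge ch/a_2$. On the other hand, $|(\bar x-x)\cdot e_h|\le Ch/a_1$. Therefore $|(\bar x-x)\cdot e|\le C\eta|\bar x-x|$, and $G$ lies in a Lipschitz graph.
\end{proof}

\section{Continuous densities}\label{continuous}

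In this section $f\in C(\Omega)$ and $g\in C(\overline{\Omega^*})$.

\subsection{Improvement of flatness}

The first lemma is a half-space counterpart of the $C^{1,1-\epsilon}$ estimates for convex domains in \cite{C96,CT25}. We include a direct proof.

\begin{lemma}\label{round}
For every $\epsilon>0$ there is $\tau_0>0$ such that, if $w\in\KK$ and $\mu_w=\kappa\one_H$, then the sets $M_\tau=M_\tau(0)$ of $w$ satisfy
\[
B_{\tau^{1/2+\epsilon}}\subset M_\tau\subset B_{\tau^{1/2-\epsilon}}\qquad(\tau\le\tau_0).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{strict} and compactness, $M_\tau\to\{0\}$ uniformly, and the normalized sections at $0$ again belong to $\KK$. By \eqref{volume}, $|M_\tau|\le C\tau^{n/2}$. It therefore suffices to prove the first inclusion for every $\epsilon$.

We use Pogorelov's estimate in the following form, see \cite{C96}. If $w$ vanishes on the boundary of a normalized convex domain and $\det D^2w$ is independent of the direction $\xi$, then $w_{\xi\xi}$ is bounded in the interior in terms of $n$, $\|w\|_\infty$ and a lower bound for $|w|$. It applies to $\kappa\one_H$ by approximation with smooth positive densities having the same invariance. This settles the case $H=\R^n$. So let $H=\{Y_n>0\}$. Then $w_{\xi\xi}\le C$ near $0$ for all unit vectors $\xi$ with $\xi_n=0$.

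\step{Step 1. The lower half.} Let $Y_n<0$ and $X\in\partial w(Y)$. The extreme points of the associated contact set lie in $\overline H\cup\partial S$, so one of them, $V$, lies in $\partial S\cap\{Y_n<0\}$. By Lemma~\ref{strict} and compactness, $V_n\le-c$ if $|Y|$ is small. For the same reason, every flat segment from $0$ to $\partial S$ ends at height at most $-c$. Letting $Y\to0$, we find a support at $0$ that touches $w$ on such a segment $[0,V^0]$. Subtract this support, so that $w\ge0=w(0)$. Monotonicity of $\partial w$ gives $X\cdot V\ge0$ and $X\cdot(Y-V^0)\ge0$, whence $|X_n|\le C|X'|$. Pogorelov's estimate and $w\ge0$ give $|X'|^2\le Cw(Y)$. Thus
\begin{equation}\label{lower}
|Dw|\le C\sqrt w\qquad\text{in }\{Y_n<0\}\text{ near }0.
\end{equation}

Let $b(\tau)=\max_{M_\tau}Y_n$. Apply the statement on flat segments to the normalized section $S_\tau(0)$. It shows that, in these coordinates, $b(\tau)V^0$ has length comparable to one and is uniformly transversal to $\partial H$. So $M_\tau$ contains $cb(\tau)V^0$, as well as a horizontal disk of radius $c\sqrt\tau$. It remains to prove $b(\tau)\ge c\tau^{1/2+\epsilon}$.

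\step{Step 2. Reflection.} We claim that there are $\eta,\sigma_0>0$ such that, if $\tau$ is small and $b(\tau)\le\eta\sqrt\tau$, then
\[
b(\sigma\tau)\ge\sigma^{1/2+\epsilon}b(\tau)\qquad\text{for some }\sigma\in[\sigma_0,\tfrac12].
\]
Otherwise, normalize $w/\tau$ on $S_\tau(0)$ along a sequence of counterexamples with $b(\tau)/\sqrt\tau\to0$ and $\sigma_0\to0$. By \eqref{lower}, its derivative along $b(\tau)V^0$ is $O(b(\tau)/\sqrt\tau)$ in the lower half. After a shear, the limit $\bar w\ge0$ is independent of $Y_n$ for $Y_n<0$. Hence $\hat w(Y)=\bar w(Y',|Y_n|)$ is convex near $0$. Its subgradients on $\partial H$ are subgradients of $\bar w$ or their reflections, so $\mu_{\hat w}$ is a constant multiple of Lebesgue measure. By Lemma~\ref{strict}, $\hat w$ is strictly convex, and therefore smooth. Thus $\bar w\le C|Y|^2$. For fixed small $\sigma$ this gives $b(\sigma\tau)\ge c\sqrt\sigma\,b(\tau)$ along the sequence, with $c$ independent of $\sigma$, a contradiction.

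Use the claim when $b(\tau)\le\eta\sqrt\tau$, and use $b(\tau/2)\ge b(\tau)/2$ otherwise. Iteration gives $b(\tau)\ge c\tau^{1/2+\epsilon}$.
\end{proof}

For $x\in E_0$ we measure the curvature of the rescaled boundary by
\[
\Theta_h(x)=\frac{\sup\{|D^2F(\bar y)z\cdot z|:\bar y\in y+2nM_h,\ z\in M_h\}}{\max\{DF(y)\cdot z:z\in M_h\}}.
\]

\begin{lemma}\label{flat}
After decreasing $r$, there are $\tau,\eta,\Theta_0,h_0>0$ such that the following hold for $x\in E_0$ and $h\le h_0$.
\begin{itemize}
\item[(i)] Suppose $|S_h\cap(\Omega^*\triangle H)|\le\eta|S_h|$, where $H$ is $\R^n$ or a half-space with $y\in\partial H$. Then $M_{\tau h}\subset\frac12M_h$ and $\Theta_{\tau h}\le\frac12\Theta_h$.
\item[(ii)] $\Theta_h\ge\Theta_0$.
\end{itemize}
\end{lemma}

\begin{proof}
As $r,h_0,\eta\to0$, the normalized potentials in (i) converge to elements of $\KK$ with constant density. By Lemma~\ref{round}, for a fixed small $\tau$ we can arrange that $\tau^{0.55}M_h\subset M_{\tau h}\subset\tau^{0.45}M_h$. Then $\Theta_{\tau h}\le\tau^{0.35}\Theta_h$, which proves (i).

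If $\Theta_h<\Theta_0$ with $\Theta_0$ small, the hypothesis of (i) holds with the tangent half-space. By induction it holds at all heights $\tau^jh$, and $\Theta_{\tau^jh}\to0$. Since $2^iM_{\tau^jh}\subset M_{\tau^{j-i}h}$, the functions $P_{h'}$ approach linear functions on every bounded set as $h'\to0$. This contradicts Lemma~\ref{nohalf}.
\end{proof}

By (ii), $\gamma\le Ca_1^2$. With \eqref{axes} and \eqref{second}, this gives
\begin{equation}\label{long}
h=o(a_1^2),\qquad\text{and}\qquad a_2=o(a_1)\ \text{ along admissible sequences}
\end{equation}
at every point satisfying \eqref{three}. So case (2) of Proposition~\ref{classification} does not occur. Neither does case (3), since there (i) would apply at all small heights and contradict (ii). Thus almost every point of $E_0$ is of type (1), and lies in some $E_\delta$.

\subsection{Typical points}

For $G\subset E_0$, write $y'(G)=\{(Du(x))':x\in G\}$.

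\begin{lemma}\label{typical}
If $\HH^{n-1}(E_0)>0$, there are a compact set $G\subset E_0$ with $\HH^{n-1}(G)>0$ and matrices $\mathsf M(x)\ge0$ of rank $n-2$, continuous in $x\in G$, such that uniformly on $G$
\begin{equation}\label{expansion}
\Delta\bigl(x,(y'+d,\varrho(y'+d))\bigr)=\tfrac12\mathsf M(x)d\cdot d+o(|d|^2)\qquad(d\to0).
\end{equation}
Moreover, $|y'(G')|\le C\HH^{n-1}_\infty(G')$ for all Borel sets $G'\subset G$.
\end{lemma}

\begin{proof}
By \eqref{tube}, sets with $|z(G)|=0$ are $\HH^{n-1}$-null. So at almost every $x$ the Lipschitz map $y'(z)$ has a derivative $N$ at $z(x)$. As a function of $z$,
\[
z_{Q,\zeta}=z+(Q-I)y'(z)-\zeta D\varrho(y'(z)).
\]
Let $J_{Q,\zeta}$ be the absolute value of its Jacobian. Call $x$ \emph{negligible} if the infimum of $J_{Q,\zeta}/\sqrt{\lambda_Q\det Q}$ over compatible pairs $(Q,\zeta)$ is zero at $z(x)$. Given $\epsilon>0$, the negligible points split into countably many Borel sets, on each of which a single compatible pair makes this ratio less than $\epsilon$. By \eqref{tube} and the area formula, their intersection with $E_\delta$ has measure at most $C\epsilon/\delta$. Hence the negligible points form a null set.

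If $N$ is singular, take a unit vector $\omega$ with $\omega^{\mathsf T}N=0$, and let $Q=I+t\,\omega\otimes\omega$ and $\zeta=0$. Then $J_{Q,0}=1$, and $t\to\infty$ shows that $x$ is negligible.

Suppose $N$ is invertible. The map $y'\mapsto z$ is the gradient of $v(y',\varrho(y'))+\frac12|y'|^2$, and it has derivative $N^{-1}$ at the point. So \eqref{expansion} holds at $x$ with $\mathsf M=N^{-1}-I-x_nD^2\varrho\ge0$, and $J_{Q,x_n}=|\det N|\det(\mathsf M+Q)$. For $Q=\mathsf M+\epsilon I$ the ratio is at most $C(\det Q/\epsilon)^{1/2}$. It tends to zero with $\epsilon$ if $\operatorname{rank}\mathsf M\le n-3$. If $\operatorname{rank}\mathsf M=n-1$, then $\operatorname{diam}\Gamma_h\le C\sqrt h$, which by \eqref{long} is impossible in $E_\delta$. So the rank is $n-2$ almost everywhere.

Take a Frostman measure $\mathfrak m$ on $E_0$. It vanishes on $\HH^{n-1}$-null sets, so $z_\#\mathfrak m$ is absolutely continuous. By the theorems of Lusin and Egorov, there is a compact set $G$ with $\mathfrak m(G)>0$ on which $\mathsf M$ is continuous, \eqref{expansion} is uniform, and the density of $z_\#\mathfrak m$ at $z(x)$ is bounded below. Since $z$ is injective on $E_0$, we get $|y'(G')|\le C|z(G')|\le C\mathfrak m(G')\le C\HH^{n-1}_\infty(G')$.
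\end{proof}

We now write $Y=(t,\xi,s)\in\R\times\R^{n-2}\times\R$. When $n=2$ the variable $\xi$ is absent.

\begin{lemma}\label{limit}
If $\HH^{n-1}(E_0)>0$, there are a convex function $w$ in $B_1$ and a nonempty open piece $\SSS\subset B_{1/4}$ of a smooth graph
\[
s=q(t,\xi)=q_0(t)+q_1(t)\cdot\xi
\]
with the following properties.
\begin{itemize}
\item[(a)] Near $\SSS$ we have $\mu_w=\kappa\one_{\{s>q\}}$, with $\kappa>0$.
\item[(b)] $\HH^{n-1}(\partial w(O))>0$ for every nonempty relatively open $O\subset\SSS$.
\item[(c)] The function $\psi(t,\xi)=w(t,\xi,q(t,\xi))$ is a quadratic polynomial in $\xi$, with Hessian $\mathsf A(t)\approx I$.
\item[(d)] There is no extreme point $\hat Y\in\SSS$ at which $w$ is differentiable and its support $\ell$ satisfies $w-\ell\ge c|Y-\hat Y|^2$ on $\SSS$ near $\hat Y$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. The limit.} Let $G$ be as in Lemma~\ref{typical}. Apply Lemma~\ref{selection} to $Z_h$ and Lebesgue measure on the complement of $z(G)$. By \eqref{box}, it also applies to the interior of $\Gamma_h'=\{y_1':y_1\in\Gamma_h\}$ and Lebesgue measure on the complement of $y'(G)$. Hence, for almost every $x\in G$,
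\begin{equation}\label{density}
|Z_h(x)\setminus z(G)|+|\operatorname{int}\Gamma_h'\setminus y'(G)|=o(\mathsf c_h).
\end{equation}
Fix such an $x$ of type (1), and let $h\to0$ along the corresponding sequence. Along a subsequence, $w_h(Y)=\Delta(x,y+T_hY)/h$ converges locally uniformly in $B_1$ to a convex function $w$. After a rotation of $Y''$, the set $\{P>0\}$ has the form $\{s>q\}$ near the given zero. Let $\SSS$ be a small piece of its boundary. The corresponding pieces $\SSS_h$ of $\{P_h=0\}$ converge to $\SSS$ in $C^2$. By \eqref{volume} and \eqref{axes}, $\det T_h\approx h^{n/2}$. Now (a) follows from \eqref{equation}.

\step{Step 2. The image of the boundary.} Take an arc in $\SSS_h$ along which $t$ changes by a fixed amount. The part of $Z_h(x)$ that it generates has measure at least $c\,\mathsf c_h$, so by \eqref{density} it contains $z(\bar x)$ for some $\bar x\in G$. By \eqref{overlap}, $Du(\bar x)$ is within $C\sqrt h$ of a point $y_1$ of the arc. By \eqref{expansion} and the Lipschitz bound for $\Delta$, we have $\Delta(\bar x,\cdot)\le Ch$ on the disk of radius $\sqrt h$ about $y_1$ in the tangent plane. By \eqref{macbeath}, this disk lies in $y_1+CM_h$.

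So at the corresponding point of $\SSS_h$, the map $T_h$ stretches all tangent vectors by at least $c\sqrt h$, and one of them by at least $ca_1$. Its tangential Jacobian there is at least $c\,\mathsf c_h$. This Jacobian equals $|\det T_h|\,|DF|/(\gamma|DP_h|)$, so the lower bound holds on all of $\SSS_h$.

Let $O\subset\SSS$ be a nonempty relatively open set, and take $O'\Subset O$. Let $G_h$ be the set of $\bar x\in G$ for which $Du(\bar x)$ lies in the part of $\SSS_h$ over $O'$. By \eqref{density} and Lemma~\ref{typical},
\[
\HH^{n-1}_\infty(G_h)\ge c\,|y'(G_h)|\ge c_{O'}\,\mathsf c_h.
\]
In particular, every point of $\SSS$ is a limit of normalized points of $Du(G)$. In the coordinates $X=T_h^{\mathsf T}(\bar x-x)/h$, the sets $G_h$ accumulate only on the compact set $\partial w(\overline{O'})$. A ball of radius $\rho$ in these coordinates has $\HH^{n-1}_\infty$-measure at most $C\rho^{n-1}\mathsf c_h$ in the original ones. Thus $\partial w(\overline{O'})$ cannot be null, and (b) follows.

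\step{Step 3. The rulings.} The endpoints of the arc in Step 2 lie in $\Gamma_h$. By \eqref{long}, their difference has length comparable to $a_1$ and direction $\pm e_h+o(1)$. So $e_h$ is asymptotically tangent to $\partial\Omega^*$ at $y$, and \eqref{expansion} and \eqref{long} give $\mathsf M(x)e_h'\to0$.

Fix $\hat Y\in\SSS$. Choose $x_h\in G$ such that $y_h=Du(x_h)$ tends to $\hat Y$ in normalized coordinates. Let $W_h$ be the space of tangent vectors at $y_h$ orthogonal to $e_h$. Then $\mathsf M(x_h)d'\cdot d'\approx|d|^2$ for $d\in W_h$. By \eqref{expansion} and the continuity of $Dv$,
\[
\Delta(x_h,y_h+d)=\tfrac12\mathsf M(x_h)d'\cdot d'+o(h)\qquad(d\in W_h,\ |d|\le C\sqrt h).
\]
By \eqref{macbeath}, it follows that $|T_h^{-1}d|\approx|d|/\sqrt h$ on $W_h$. The spaces $T_h^{-1}W_h$ converge to the direction of the ruling $\SSS\cap\{t=\hat t\}$ through $\hat Y$. Hence $w$ is a quadratic polynomial on this ruling near $\hat Y$, with Hessian comparable to the identity. This proves (c).

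\step{Step 4. Degeneracy.} Suppose $\hat Y$ is a point as in (d), and take $x_h,y_h$ as in Step 3. As $\sigma\to0$, the sets $M_\sigma(\hat Y)$ of $w$ shrink to $\{0\}$, and their inradius divided by $\sigma$ tends to infinity. Fix a small $\sigma$ and let $h$ be small depending on $\sigma$. In the coordinates $Y$, the section $S_{\sigma h}(y_h)$ is then close to $\hat Y$ and has inradius much larger than $\sigma$. On it, $w-\ell\le C\sigma$ by \eqref{centered}. So it meets $\SSS_h$ only within distance $C\sqrt\sigma$ of $\hat Y$, and hence only within distance $C\sigma$ of the tangent plane. On each side of this slab, $P_h$ has a constant sign in the section.

Thus there is $\sigma_1>0$ such that, for each $\sigma\le\sigma_1$, Lemma~\ref{flat}(i) applies to $x_h$ at height $\sigma h$ once $h$ is small. Since $DP(\hat Y)\ne0$, the numbers $\Theta_{\sigma_1h}(x_h)$ are bounded. A fixed number of applications therefore makes $\Theta$ smaller than $\Theta_0$. This contradicts Lemma~\ref{flat}(ii).
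\end{proof}

\subsection{The limiting boundary}

\begin{proposition}\label{rigidity}
No pair $(w,\SSS)$ has properties \textup{(a)--(d)}.
\end{proposition}

\begin{proof}
These properties pass to open pieces of $\SSS$, so we may shrink $\SSS$ freely.

\step{Step 1. Flat segments.} We claim that a flat segment $I$ with midpoint $\hat Y\in\SSS$ is tangent to $\SSS$ but is not contained in it. Suppose instead that $I$ is transversal to $\SSS$ or lies in $\SSS$. By (c), $I$ does not lie in the ruling through $\hat Y$, so together they span a hyperplane. Take a vector $\omega$ transversal to it, choosing the positive $s$-direction if $I\subset\SSS$. Let $\ell$ be a support at $\hat Y$ with maximal slope in direction $\omega$.

The set $\{w-\ell\le h\}$ contains $I$, an $(n-2)$-disk of radius $c\sqrt h$ in the ruling, and a point $\hat Y+\rho_h\omega$ with $\rho_h\to0$ and $\rho_h/h\to\infty$. So it contains a box $K$ with edges in these directions and $|K|/h^{n/2}\to\infty$. We can place $K$ so that its long axis lies in $\{s>q\}$, and in the transversal case so that $K\subset\{s>q\}$. If $I\subset\SSS$, each slice $t=\text{const}$ of $\{s>q\}$ is a half-space containing the center of the corresponding slice of $K$. In both cases $\mu_w(\frac12K)\ge c|K|$, contradicting \eqref{volume}.

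It follows that a contact set containing a nonconstant curve in $\SSS$ has dimension at least two. The slopes of such supports form an $\HH^{n-1}$-null set, as one sees from the Legendre transform of $w|_{\overline{B_{1/2}}}$. By (b), we obtain:
\begin{equation}\label{nocurves}
\parbox{0.82\textwidth}{there is no open piece of $\SSS$ at whose points every support touches $w$ along a nonconstant curve in $\SSS$.}
\end{equation}
We shall contradict this statement.

\step{Step 2. An extreme point.} Suppose every point of $\SSS$ is the midpoint of a flat segment. By Step 1 and (c), its direction is tangent and has nonzero $t$-component. The direction is unique, since the flat directions at a point form a linear space. By Baire's theorem, on some open piece these segments have half-length at least some $\epsilon>0$. By uniqueness, their unit directions, oriented by $t$, form a continuous tangent field there.

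Let $\Gamma$ be an integral curve of this field and $\ell$ a support at $\Gamma(0)$. The function $w-\ell$ is nonnegative and is affine on each of the segments. Hence $\phi=(w-\ell)\circ\Gamma$ satisfies $|\phi'|\le\phi/\epsilon$ almost everywhere. So $\phi\equiv0$, contrary to \eqref{nocurves}. Therefore $\SSS$ contains an extreme point $Y^*$.

\step{Step 3. Differentiability near $Y^*$.} Suppose $\partial w(Y)$ is not a singleton, with $Y$ close to $Y^*$. Write $(Y,w(Y))$ as a convex combination of at most $n+1$ extreme points of the epigraph of $w|_{\overline{B_{1/2}}}$. Flat segments centered near $Y^*$ are short. So by \eqref{vertex}, the point of largest weight is also close to $Y^*$. Its subdifferential contains $\partial w(Y)$. We may therefore assume that $Y$ is extreme.

Choose $\omega$ close to the positive $s$-direction so that $\omega\cdot\partial w(Y)$ is an interval of length $L>0$. Let its endpoints be attained at $X^+$ and $X^-$. Subtract the support with slope $X^+$, and put $\ell(Z)=(X^+-X^-)\cdot(Z-Y)$. By \eqref{centered}, $w$ and $|\ell|$ are at most $C_1h$ on $S_h(Y)$. The map
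\[
\Phi(Z)=Z+JL^{-1}(\ell(Z)+C_1h)\,\omega
\]
has determinant $1+J$. For small $h$ it sends $S_h(Y)\cap\{s>q\}$ into $\{s>q\}$. As $h\to0$ the sections shrink to $Y$, where the largest slope of $w$ in direction $\omega$ is zero. Hence $w\le C_1h+o(h)$ on $\Phi(S_h(Y))$ for fixed $J$. For large $J$ this contradicts Lemma~\ref{squeeze}. So, after shrinking $\SSS$, we have $w\in C^1$ near $\SSS$.

Suppose now that $w-\ell\ge c|Y-\hat Y|^2$ on $\SSS$ near $\hat Y$. Since $w\in C^1$, a similar bound holds on the tangent plane. By Step 1, $\hat Y$ is extreme. Thus (d) excludes such a bound at every point of $\SSS$.

\step{Step 4. An equation on $\SSS$.} The coefficients of the quadratic polynomial $\psi(t,\cdot)$ are $C^1$ in $t$. Let $\zeta(t,\xi)$ be the value of $w_s$ on $\SSS$, and for $\zeta\in\R$ define the continuous function
\[
\mathsf g(t,\xi,\zeta)=\zeta q_{tt}+\mathsf A^{-1}(\psi_{t\xi}-\zeta q_{t\xi})\cdot(\psi_{t\xi}-\zeta q_{t\xi}).
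\]
Fix a point $(t,\xi)$, with support $\ell$ and $\zeta=\zeta(t,\xi)$. On $\SSS$, the function $w-\ell$ is $\psi-\zeta q$ minus its tangent affine function. Its value at $(t+\rho,\xi+\eta)$ is
\begin{multline*}
\psi(t+\rho,\xi)-\psi(t,\xi)-\rho\psi_t(t,\xi)-\tfrac12\rho^2\mathsf g(t,\xi,\zeta)\\
+\tfrac12\bigl|\mathsf A^{1/2}\eta+\rho\mathsf A^{-1/2}(\psi_{t\xi}-\zeta q_{t\xi})\bigr|^2+o(\rho^2+|\eta|^2).
\end{multline*}
This is nonnegative, and by Step 3 it is not bounded below by $c(\rho^2+|\eta|^2)$. For fixed $\xi$, let $\chi$ be $\psi(\cdot,\xi)$ minus a second primitive of $\mathsf g(\cdot,\xi,\zeta(\cdot,\xi))$. We have shown that at every $t$,
\[
\liminf_{\rho\to0}\rho^{-2}\bigl(\chi(t+\rho)-\chi(t)-\rho\chi'(t)\bigr)=0.
\]
So $\chi$ is convex. If it were not affine, a parabola with positive opening would touch it from below at some point. Hence $\chi$ is affine. Consequently $\psi\in C^2$, and
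\[
\mathsf D(t,\xi,\zeta):=\psi_{tt}(t,\xi)-\mathsf g(t,\xi,\zeta)\quad\text{vanishes at }\zeta=\zeta(t,\xi).
\]
Note that $\mathsf D$ is a concave polynomial of degree at most two in $\zeta$.

\step{Step 5. Contact curves.} For $X\in\R^{n-2}$, let
\[
\Psi(t,X,\zeta)=\min_\xi\{\psi(t,\xi)-\zeta q(t,\xi)-X\cdot\xi\}.
\]
The minimizer $\xi(t,X,\zeta)$ is affine in $(X,\zeta)$, with $\partial_\zeta\xi=\mathsf A^{-1}q_1$, and
\[
\Psi_{tt}(t,X,\zeta)=\mathsf D\bigl(t,\xi(t,X,\zeta),\zeta\bigr).
\]
Suppose $(X,\zeta)=(w_\xi,w_s)$ at a point $(t_1,\xi_1)$ of $\SSS$. Then $\xi(t_1,X,\zeta)=\xi_1$, and $\Psi(\cdot,X,\zeta)$ lies above its tangent line at $t_1$ as long as the minimizer stays in $\SSS$. If $\Psi(\cdot,X,\zeta)$ is affine near $t_1$, the support at this point touches $w$ along the curve $t\mapsto(t,\xi(t,X,\zeta))$.

Assume first that $\partial_\zeta\mathsf D(t,\xi,\zeta(t,\xi))\equiv0$. Then $\mathsf D\le0$ for all $\zeta$. So each function $\Psi(\cdot,X,\zeta)$ above is concave near $t_1$, hence affine. This contradicts \eqref{nocurves}.

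Otherwise, work near a point $(t_0,\xi_0)$ where this derivative is nonzero. After a shear in $s$ we may assume $q_1(t_0)=0$. Then $\partial_\zeta\Psi_{tt}\ne0$ nearby. So $\Psi_{tt}$ vanishes exactly on a continuous graph $\zeta=\mathsf Z(t,X)$, and it has the sign of $\pm(\zeta-\mathsf Z(t,X))$. Say the sign is $+$; the other case is symmetric. Since $\zeta(t,\xi)$ is the only nearby root of $\mathsf D(t,\xi,\cdot)$, we have $(w_\xi,w_s)=(X,\mathsf Z(t,X))$ at the point $(t,\xi(t,X,\mathsf Z(t,X)))$. Every nearby point of $\SSS$ arises in this way.

If $\mathsf Z(\cdot,X)$ were not constant, there would be $t_1\ne t_2$ with $\mathsf Z(t,X)>\mathsf Z(t_1,X)$ for $t$ strictly between them. There $\Psi(\cdot,X,\mathsf Z(t_1,X))$ would be strictly concave, and so would fall below its tangent line at $t_1$. Therefore $\mathsf Z$ does not depend on $t$, and $\Psi(\cdot,X,\mathsf Z)$ is affine. This again contradicts \eqref{nocurves}.
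\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Countably many neighborhoods $E_0$ cover $E$. Each has $\sigma$-finite $\HH^{n-1}$-measure by Proposition~\ref{sigmafinite}. For continuous densities each is null, by Lemma~\ref{limit} and Proposition~\ref{rigidity}. The proof used $m=\lceil20/\beta\rceil+1$ derivatives of the boundary, so the dependence of $m$ follows from Proposition~\ref{holder}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $\Sigma=A\cup E$, and $A$ lies in countably many Lipschitz graphs. Both assertions now follow from Proposition~\ref{key}.
\end{proof}

\end{document}
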